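# The exact gaps between the multiplier spaces $M_d(\mathbb N)$, and power bounded operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** Pisier proved that $M_2(\mathbb N)\ne M_3(\mathbb N)$, by means of functions supported in $[0,N]$ whose two norms differ by a factor $(\log N)^{1/2}$. We show that for all $2\le d<k$ the largest ratio between the $M_k$ and $M_d$ norms of a function supported in $[0,N]$ has exact order
$$(\log N)^{(k-d)/(k-2)}.$$
In particular, the true gap in Pisier's theorem is $\log N$. The same factor separates completely bounded from shift-bounded multipliers of $H^1$, and Peller's tensor norm from the norms defined by power bounded operators. We also show that the gap between two different power bounds lies between two positive powers of $\log N$, whose exponents are asymptotically equivalent as the larger bound tends to infinity.

## §0. Introduction

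This paper concerns two questions of Peller [Pe1] about the size of $P(T)$, where $P(z)=\sum a_tz^t$ is a polynomial and $T$ is a power bounded operator on a Hilbert space. For $c\ge1$ put
$$|||P|||_c=\sup\{\|P(T)\|:\ \sup\nolimits_t\|T^t\|\le c\}.$$
Let $\|P\|_{\mathcal L}$ be the infimum of the norms, in the injective tensor product $\ell_1\check\otimes\ell_1$, of the matrices whose antidiagonal sums are the $a_t$. Peller showed that $|||P|||_c\le Cc^2\|P\|_{\mathcal L}$. He asked whether this can be reversed, and whether the norms $|||\cdot|||_c$, $c>1$, are mutually equivalent. See [Bo, Pe2] for related results and [ALZ] for continuous semigroups.

Pisier [P1] answered the first question negatively. He used a chain of spaces of functions on $\mathbb N$, defined in §1:
$$B_1\subset B_c\subset\cdots\subset M_4\subset M_3\subset M_2 .$$
Here $B_c$ is dual to $|||\cdot|||_c$, and $M_2$ is dual to $\|\cdot\|_{\mathcal L}$ up to Grothendieck's constant. His main theorem is that $M_2\ne M_3$. He conjectured that all the $M_d$ are distinct, and observed that this would settle the second question. The operator valued analogue of the conjecture follows from work of Kalton and Le Merdy [KLM]. The analogue for free groups is proved in [P2].

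To measure the gap between two spaces $Z\subset Y$ of the chain, put
$$\Gamma_N(Y,Z)=\sup\{\|\varphi\|_Z/\|\varphi\|_Y:\ \varphi\ne0,\ \operatorname{supp}\varphi\subset[0,N]\}.$$
Pisier's example gives $\Gamma_N(M_2,M_3)\gtrsim(\log N)^{1/2}$, and the exponent $1/2$ is exact for the unconditional versions of the two norms [P1, Theorem 2.8]. Peller's method gives the upper bound $C\log N$. Our main result, Theorem 2.1, is
$$\Gamma_N(M_d,M_k)\asymp(\log N)^{\frac{k-d}{k-2}}\qquad(2\le d<k).\tag{0.1}$$
Thus the gap between $M_d$ and $M_{d+1}$ has order $(\log N)^{1/(d-1)}$. The qualitative conjecture is a consequence of the lower bound.

That bound comes from two explicit examples, for $k=3$ and $k=4$, and from an operation on power bounded operators which raises $k$ by two without raising the power bound. For the upper bound we sort the variables $t_1,\dots,t_k$ by their numbers of binary digits, and merge neighbouring variables whose sizes are close enough.

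In §3 we apply the same tools to the spaces $B_c$. For $d\ge3$ and $c>1$ we obtain
$$\Gamma_N(M_d,B_c)=\log N\cdot\exp\big(-\Theta(\sqrt{\log\log N})\big).$$
We also give a quantitative negative answer to Peller's second question. For fixed $c<c'$ we do not find the exact exponent of $\Gamma_N(B_{c'},B_c)$, but we determine it up to a factor which tends to $1$ as $c'\to\infty$.

## §1. Notation and background

We write $\mathbb N=\{0,1,\dots\}$, and intervals of indices are intervals of integers. The circle carries normalized Lebesgue measure. We assume $N\ge3$. The letter $C$ denotes absolute constants, while the constants in $\lesssim$, $\asymp$ and $O(\cdot)$ may depend on $d,k,c,c'$.

For $\Phi\colon\mathbb N^k\to\mathbb C$, the Haagerup norm $\|\Phi\|_h$ is the infimum of $\prod_i\sup_t\|\xi_i(t)\|$ over all factorizations
$$\Phi(t_1,\dots,t_k)=\xi_1(t_1)\cdots\xi_k(t_k),\qquad \xi_i(t)\in B(H_i,H_{i-1}),$$
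where the $H_i$ are Hilbert spaces and $H_0=H_k=\mathbb C$. This norm does not increase if we freeze a variable, compose a variable with a map $\mathbb N\to\mathbb N$, or multiply by a function of one variable bounded by $1$.

For $\varphi\colon\mathbb N\to\mathbb C$ put
$$\|\varphi\|_{M_k}=\|\varphi(t_1+\dots+t_k)\|_h,$$
$$\|\varphi\|_{B_c}=\inf\{\|\xi\|\|\eta\|:\ \varphi(t)=\langle T^t\xi,\eta\rangle,\ \sup\nolimits_t\|T^t\|\le c\}.$$
The spaces $M_k=M_k(\mathbb N)$ and $B_c$ consist of the functions of finite norm. We have $M_1=\ell_\infty$ and
$$\|\varphi\|_{M_d}\le\|\varphi\|_{M_k}\le c^k\|\varphi\|_{B_c}\qquad(d\le k).\tag{1.1}$$
For polynomials $F$ and $P=\sum a_tz^t$,
$$\|\widehat F\|_{B_1}\le\|F\|_1,\qquad \Big|\sum a_t\varphi(t)\Big|\le\|\varphi\|_{B_1}\|P\|_\infty.\tag{1.2}$$
The second estimate is von Neumann's inequality.

Each of these spaces $Y$ is the isometric dual of the polynomials, with the norm $\|\cdot\|_{Y_*}$ induced by the pairing $\sum a_t\varphi(t)$ [P1, §1]. For $Y=B_c$ this norm is $|||\cdot|||_c$, and for $Y=M_2$ it is equivalent to $\|\cdot\|_{\mathcal L}$. Let $\Gamma_N^*(Y,Z)$ be the supremum of $\|P\|_{Y_*}/\|P\|_{Z_*}$ over $\deg P\le N$. The de la Vallée Poussin kernel gives a function of $B_1$ norm at most $3$ which equals $1$ on $[0,N]$ and vanishes beyond $2N$. Multiplication by it has norm at most $3$ on each of our spaces. Hence
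$$\Gamma_N^*\le3\Gamma_{2N},\qquad\Gamma_N\le3\Gamma^*_{2N}.\tag{1.3}$$

We say that a variable *separates* the functions $\Phi_1,\dots,\Phi_n$ if, for each value of that variable, at most one $\Phi_p$ is not identically zero.

**Lemma 1.1.** *Let $\Phi_1,\dots,\Phi_n$ be functions of $k\ge2$ variables with $\|\Phi_p\|_h\le1$. Then $\|\sum\Phi_p\|_h\le\sqrt n$ if the first or the last variable separates them, and $\|\sum\Phi_p\|_h\le1$ if both do.*

**Proof.** Take the direct sum of factorizations of the $\Phi_p$. The first factor is a row with $n$ entries, the last is a column, and the others are diagonal. If the first or last variable separates, the corresponding factor can be taken to have at most one nonzero entry at each point. ∎

The next lemma is a dual form of Peller's logarithmic estimate [Pe1].

**Lemma 1.2.** *For finitely supported $\alpha,\beta$ on $\mathbb N$,*
$$\|(\alpha*\beta)\varphi\|_{B_1}\le\|\alpha\|_2\|\beta\|_2\|\varphi\|_{M_2}.$$
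*In particular $\Gamma_N(M_2,B_1)\le C\log N$.*

**Proof.** If $\varphi(i+j)=\xi_1(i)\xi_2(j)$, then $(\alpha*\beta)\varphi$ is the coefficient sequence of
$$\Big(\sum\alpha_iz^i\xi_1(i)\Big)\Big(\sum\beta_jz^j\xi_2(j)\Big).$$
Apply (1.2) and Cauchy–Schwarz. For the last assertion, let $\alpha=\beta$ consist of the first $N+1$ Taylor coefficients of $(1-z)^{-1/2}$. Then $\alpha*\beta=1$ on $[0,N]$ and $\|\alpha\|_2^2\le C\log N$. ∎

Part (iii) below is essentially the Key Lemma of [P2, §2], which rests on ideas from [Pe1, BP]. We include a proof.

**Lemma 1.3.** *Let $\varphi\ne0$ be finitely supported. Let $S$ be the backward shift and $V$ the span of the functions $S^t\varphi$.*

(i) *$\|\varphi\|_{B_c}$ is the infimum of $\|\varphi\|_V\|\mathrm{ev}_0\|_{V^*}$ over the Hilbert norms on $V$ for which $\sup_t\|S^t\|\le c$. Here $\mathrm{ev}_0$ is evaluation at $0$.*

(ii) *$\log\|\varphi\|_{B_c}$ is a convex function of $\log c$.*

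(iii) *$\|\varphi\|_{B_c}\le|\varphi(0)|+\sum_{k\ge1}c^{-k}\|\varphi\|_{M_k}$.*

**Proof.** Suppose that operators $\sigma(t)$ of norm at most $c$ and vectors $\xi,\eta$ satisfy
$$\langle\sigma(t_1)\cdots\sigma(t_k)\xi,\eta\rangle=\varphi(t_1+\dots+t_k)\quad\text{for all }k\ge0.\tag{1.4}$$
On the span of the vectors $\sigma(t_1)\cdots\sigma(t_k)\xi$, define $(\pi x)(t)=\langle\sigma(t)x,\eta\rangle$. Then $\pi$ maps onto $V$, $\pi\sigma(t)=S^t\pi$, and $(\pi x)(0)=\langle x,\eta\rangle$. The quotient norm on $V$ is therefore a Hilbert norm with
$$\|S^t\|\le c,\qquad\|\varphi\|_V\le\|\xi\|,\qquad\|\mathrm{ev}_0\|\le\|\eta\|.$$
Since $\varphi(t)=\mathrm{ev}_0(S^t\varphi)$, the choice $\sigma(t)=T^t$ proves (i). Complex interpolation between two Hilbert norms on $V$ then gives (ii).

For (iii), write $\varphi(t_1+\dots+t_k)=\gamma_k\xi_1(t_1)\cdots\xi_k(t_k)$ with contractive factors and $\gamma_k\le(1+\varepsilon)\|\varphi\|_{M_k}$. On $H_0\oplus\dots\oplus H_k$, let $\sigma_k(t)$ vanish on $H_0$ and map $H_i$ into $H_{i-1}$ by $c\,\xi_i(t)$. Take positive scalars of size $(c^{-k}\gamma_k)^{1/2}$ as the vectors in $H_k$ and $H_0$. The resulting coefficient equals $\varphi(t_1+\dots+t_k)$ on products of length $k$, and vanishes on products of any other length. The direct sum over $k$, with a one dimensional summand for $k=0$, satisfies (1.4). This proves (iii). ∎

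## §2. Main results

**Theorem 2.1.** *For all integers $2\le d<k$,*
$$\Gamma_N(M_d,M_k)\asymp(\log N)^{\frac{k-d}{k-2}}.$$
*For given $k$ and $N$, one function attains this order for all $d$ at once.*

**Corollary 2.2.** *For every $c\ge1$,*
$$\sup_{\deg P\le N}\frac{\|P\|_{\mathcal L}}{|||P|||_c}\asymp\log N .$$

**Proof.** By (1.1),
$$c^{-3}\Gamma_N(M_2,M_3)\le\Gamma_N(M_2,B_c)\le\Gamma_N(M_2,B_1).$$
Apply Theorem 2.1, Lemma 1.2 and (1.3). ∎

The next three lemmas serve for the lower bound. Given an integer $b\ge2$, put $\omega=e^{2\pi i/b}$ and
$$\varphi^{(p)}(t)=b^{-2}\sum_{0\le i,j<b}\omega^{-p(i+j)}\varphi(i+t+j).$$
This function depends only on $p$ modulo $b$. The first lemma is a multilinear variant of Pisier's shift-boundedness inequality [P1, Lemma 2.3].

**Lemma 2.3.** *For $k\ge1$ we have $\sum_{p=1}^b\|\varphi^{(p)}\|_{M_k}\le\|\varphi\|_{M_{k+2}}$.*

**Proof.** Let $\varphi(i+t_1+\dots+t_k+j)=\xi_0(i)\xi_1(t_1)\cdots\xi_{k+1}(j)$ with contractive factors. Put
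$$x_p=b^{-1}\sum_{i<b}\omega^{-pi}\xi_0(i),\qquad y_p=b^{-1}\sum_{j<b}\omega^{-pj}\xi_{k+1}(j).$$
Then $\|\varphi^{(p)}\|_{M_k}\le\|x_p\|\|y_p\|$. By Parseval's identity, $\sum\|x_p\|^2\le1$ and $\sum\|y_p\|^2\le1$. ∎

As in [P1], our basic examples place rotated kernels in successive dyadic blocks. Here each block contains many kernels, spread evenly through it.

**Lemma 2.4.** *Let $k\in\{3,4\}$ and let $\lambda\ge2$ be a power of $2$. There is a function $\varphi$ supported in $[2,L)$, with $\log L\le C\lambda^{k-2}$, such that*
$$\|\varphi\|_{M_j}\le C\lambda^{j-2}\quad(j\ge1),\qquad\|\varphi\|_{M_k}\ge\lambda^{k-2}/C.$$

**Proof.** Put $b=\lambda^2$, $n=\lambda^{k-2}$, and $N_p=2^pb$ for $1\le p\le n$. Let
$$K(z)=b^{-1}(1+z+\dots+z^{b-1})^2=\sum\kappa(r)z^r.$$
Then $\|K\|_1=1$, $0\le\kappa\le1$ and $\sum\kappa(r)=b$. By Cauchy–Schwarz, $\gamma:=b^{-1}\sum\kappa(r)^2\ge1/2$.

Let $(\varepsilon_u)$ be the Rudin–Shapiro signs [Ru]. For every interval $I$,
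$$\Big\|\sum_{u\in I}\varepsilon_uz^u\Big\|_\infty\le C|I|^{1/2}.\tag{2.1}$$
Indeed, this holds with $C=\sqrt2$ on dyadic intervals, and any interval is a disjoint union of dyadic ones, at most two of each length. Define
$$F_p(z)=\frac1n\sum_{n\le u<2n}z^{uN_p}K(\omega^{pn+u}z)\qquad\text{if }k=3,$$
$$F_p(z)=\frac1{\sqrt n}\sum_{n\le u<2n}\varepsilon_uz^{uN_p}K(\omega^pz)\qquad\text{if }k=4.$$
Let $\varphi_p=\widehat F_p$ and $\varphi=\sum_{p=1}^n\varphi_p$.

The term indexed by $(p,u)$ has spectrum in $[uN_p,(u+1)N_p)$, and these intervals are disjoint. This gives the assertion on the support, and $\|\varphi\|_{M_1}\le1/\lambda$. Also $\|F_p\|_1\le C$, so $\|\varphi\|_{B_1}\le Cn$. This gives the upper estimate for all $j\ge k$. It remains for $j=2$, and for $j=3$ when $k=4$.

*Local estimates.* Let $R=\nu N_p$, where $1\le\nu\le2n$ is an integer. We claim that
$$\|\varphi_p(s+t)1_{s<R}\|_h\le C(\nu/n)^{1/2},\tag{2.2}$$
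and that, when $k=4$,
$$\|\varphi_p(s+t+s')1_{s<R}1_{s'<R}\|_h\le C(\nu/n)^{1/2}.\tag{2.3}$$
Let $F_{p,l}$ be the part of $F_p$ with $l\nu\le u<(l+3)\nu$. In both expressions we may replace $\varphi_p$ by $\widehat F_{p,l(t)}$, where $l(t)=\lfloor t/R\rfloor$.

If $k=3$, then $\|F_{p,l}\|_1\le3\nu/n$, and $F_{p,l}\ne0$ for at most $4n/\nu$ values of $l\ge0$. The variable $t$ separates the corresponding pieces, so Lemma 1.1 gives (2.2).

If $k=4$, then by (2.1) the function $w=\sup_l|F_{p,l}|$ has integral at most $C(\nu/n)^{1/2}$. The formula
$$\widehat F_{p,l(t)}(s+t+s')=\int\bar z^{s}\cdot\frac{\bar z^{t}F_{p,l(t)}}{w}\cdot\bar z^{s'}\,w$$
is a factorization through $L^2(w)$ with a contractive middle factor. This proves (2.3), and hence (2.2).

*Summation over $p$.* Put $j_0=\log_2n\ge1$ and
$$I_{p,j}=[2^{-j}nN_p,\,2^{1-j}nN_p)\quad(0\le j\le j_0),\qquad I_{p,j_0+1}=[0,N_p).$$
For fixed $p$ these intervals partition $[0,2nN_p)$. For fixed $j\le j_0$ they are disjoint as $p$ varies.

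Split $\varphi(s+t)$ into the pieces
$$\sum_p\varphi_p(s+t)1_{I_{p,i}}(s)1_{I_{p,j}}(t).$$
Only those with $\min(i,j)\le1$ are nonzero. By (2.2) and symmetry, each summand has norm at most $C2^{-\max(i,j)/2}$. If $i,j\le j_0$, both variables separate, so the same bound holds for the whole piece. Each of the at most four other pieces has norm at most $C\sqrt n\,2^{-j_0/2}=C$. Thus $\|\varphi\|_{M_2}\le C$.

When $k=4$, split $\varphi(s+t+s')$ in the same way, according to $s\in I_{p,i}$ and $s'\in I_{p,j}$. By (2.3) and Lemma 1.1, a piece has norm at most $C\sqrt n\,2^{-\max(i,j)/2}$ unless $i=j=j_0+1$. The remaining piece has norm at most $Cn\,2^{-j_0/2}$. Thus $\|\varphi\|_{M_3}\le C\sqrt n=C\lambda$.

*Lower estimates.* If $k=3$, the integers $pn+u$ represent each residue modulo $b=n^2$ exactly once, and $\varphi^{(pn+u)}(uN_p)=\gamma/n$. Lemma 2.3 gives $\|\varphi\|_{M_3}\ge b\gamma/n\ge\lambda/2$.

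If $k=4$, put $\chi(u)=\varphi^{(p)}(uN_p)$. Then $\chi(u)=\gamma n^{-1/2}\varepsilon_u$ on $[n,2n)$. Apply Lemma 1.2 with $\alpha=n^{-1}1_{[0,n)}$ and $\beta=1_{[0,2n)}$, whose convolution is $1$ on $[n,2n)$. Pairing with $\sum_{n\le u<2n}\varepsilon_uz^u$, and using (1.2) and (2.1), we get
$$\|\varphi^{(p)}\|_{M_2}\ge\|\chi\|_{M_2}\ge1/C.$$
Lemma 2.3 now gives $\|\varphi\|_{M_4}\ge b/C$. ∎

We say that $\psi$ is *of type $(\theta,L)$* if $\psi(1)=0$ and $\psi(t)=\langle T^t\xi,\eta\rangle$, where $\xi,\eta$ are orthonormal and
$$T^*\xi=0,\qquad T\eta=0,\qquad T^L=0,\qquad\sup\nolimits_t\|T^t\|\le\theta .$$
Such a function is supported in $[2,L)$ and satisfies $\|\psi\|_{B_\theta}\le1$. The integer $L$ may always be increased. The point of the next lemma is that $\theta$ does not change.

**Lemma 2.5.** *Let $b\ge2$, $k\ge1$, $\theta\ge1+\sqrt b$ and $L\ge\max(4b,k)$. If $\psi$ is of type $(\theta,L)$, there is a function $\widetilde\psi$ of type $(\theta,L^{2b})$ with*
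$$\|\widetilde\psi\|_{M_{k+2}}\ge\frac b{16}\|\psi\|_{M_k}.$$

**Proof.** Let $T\in B(H)$, $\xi$, $\eta$ represent $\psi$. Put $N_p=L^{2p-1}$ and
$$\Omega=\{(p,v):1\le p\le b,\ 0\le v<N_p\},\qquad\mathcal K=\ell_2(\Omega)\otimes H.$$
Let $\mathbf T$ be the direct sum of the rotated $N_p$-th roots of $T$ given by induction from $N_p\mathbb N$ to $\mathbb N$. Explicitly,
$$\mathbf T^t(e_{p,v}\otimes x)=\omega^{pt}e_{p,v'}\otimes T^ux,\quad\text{where }v+t=uN_p+v',\ 0\le v'<N_p.\tag{2.4}$$
Put $g=\sum_{p,v}N_p^{-1/2}e_{p,v}$, so that $\|g\|^2=b$, and
$$\varphi(t)=\langle\mathbf T^t(g\otimes\xi),g\otimes\eta\rangle=\sum_{p=1}^b\frac{\omega^{pt}}{N_p}\sum_{v<N_p}\psi\Big(\Big\lfloor\frac{t+v}{N_p}\Big\rfloor\Big).\tag{2.5}$$
Note that $\varphi(0)=\varphi(1)=0$. We take $\widetilde\psi=\varphi/8$.

*The operator.* Let $D$ multiply $\xi$ by $2$, multiply $\eta$ by $1/2$, and fix $\{\xi,\eta\}^\perp$. We also write $D$ for $I\otimes D$. Put $\varepsilon=1/\sqrt8$ and $\widetilde H=\mathbb C\oplus\mathcal K\oplus\mathbb C$. Define $Q\colon\widetilde H\to\mathcal K$ and $J\colon\mathcal K\to\widetilde H$ by
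$$Q(a,x,a')=\varepsilon a\,g\otimes\xi+D^{-1}x,\qquad Jy=(0,Dy,\varepsilon\langle y,g\otimes\eta\rangle).$$
Since $QJ=I$, the operator $\widetilde T=J\mathbf TQ$ satisfies $\widetilde T^t=J\mathbf T^tQ$ for $t\ge1$. With $\widetilde\xi=(1,0,0)$ and $\widetilde\eta=(0,0,1)$, its coefficient is $\widetilde\psi$. All the conditions for type $(\theta,L^{2b})$ are then clear, except for the power bound.

*The power bound.* Fix $t\ge1$. We must estimate
$$\big\langle\widetilde T^t(a,x,0),(0,y,a')\big\rangle=\big\langle\mathbf T^t(\varepsilon a\,g\otimes\xi+D^{-1}x),\ \varepsilon a'g\otimes\eta+Dy\big\rangle.\tag{2.6}$$
Let $\Omega_0$ be the set of $(p,v)$ for which $u=0$ in (2.4), and $\Omega_1$ the set for which $1\le u<L$. The rest of $\Omega$ contributes nothing. Let $\Omega_i'$ be the image of $\Omega_i$ under the permutation $(p,v)\mapsto(p,v')$. Write $x_i$ for the restriction of $x$ to $\Omega_i$, and $y_i$ for that of $y$ to $\Omega_i'$. Put
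$$X_i^2=|a|^2/2+\|x_i\|^2,\qquad Y_i^2=|a'|^2/2+\|y_i\|^2.$$

On $\Omega_0$ the operator $\mathbf T^t$ acts trivially on the factor $H$. Since $\xi\perp\eta$, the contribution of $\Omega_0$ to (2.6) has modulus at most
$$\|x_0\|\|y_0\|+2\varepsilon\sqrt b\,\big(|a|\|y_0\|+\|x_0\||a'|\big)\le(1+\sqrt b)X_0Y_0.$$

The $p$-th block contains at most $\min(t,N_p)$ points of $\Omega_1$, and none if $t\ge LN_p$. The same is true of $\Omega_1'$. So the restrictions of $g$ to these sets have squared norm at most $1+L^{-1}+L^{-3}+\dots\le2$.

For $u\ge1$ we have $T^u\eta=0$ and $T^{*u}\xi=0$. In the contribution of $\Omega_1$ we may therefore discard the $\eta$-components of $\varepsilon a\,g\otimes\xi+D^{-1}x$ and the $\xi$-components of $\varepsilon a'g\otimes\eta+Dy$. If $x_1^\xi$ denotes the $\xi$-component of $x_1$, then on $\Omega_1$ the $\xi$-component of the first vector has norm at most
$$\tfrac12|a|+\tfrac12\|x_1^\xi\|\le\big(|a|^2/2+\|x_1^\xi\|^2\big)^{1/2}.$$
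Thus what remains of the first vector has norm at most $X_1$. In the same way, what remains of the second has norm at most $Y_1$. Altogether, (2.6) has modulus at most
$$\theta(X_0Y_0+X_1Y_1)\le\theta\,(|a|^2+\|x\|^2)^{1/2}(|a'|^2+\|y\|^2)^{1/2}.$$

*The lower estimate.* Let $t=uN_p+r$, with $0\le u\le k(L-1)$ and $0\le r\le2b-2$. For $p'\ne p$, either $t\le N_{p'}$ or $t\ge LN_{p'}$. Hence only the $p$-th term of (2.5) survives, and
$$\varphi(t)=\omega^{pt}\big((1-r/N_p)\psi(u)+(r/N_p)\psi(u+1)\big).$$
For these $u$ it follows that $\varphi^{(p)}(uN_p)=\omega^{puN_p}\chi_p(u)$, where
$$\chi_p=(1-\alpha_p)\psi+\alpha_pS\psi,\qquad\alpha_p=(b-1)/N_p\le1/4.$$
Since $\chi_p$ is supported in $[0,L)$, its $M_k$ norm can be computed on $[0,L)^k$. Therefore
$$\|\varphi^{(p)}\|_{M_k}\ge\|\chi_p\|_{M_k}\ge(1-2\alpha_p)\|\psi\|_{M_k}\ge\tfrac12\|\psi\|_{M_k}.$$
Lemma 2.3 completes the proof. ∎

We turn to the upper bound, and fix $k$ and $N$. Let $\ell(t)$ be the least $\ell\ge0$ with $t<2^\ell$. Define the *rank* of $t$ in position $i$ by
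$$\rho_i(t)=k\ell(t)+i-1\qquad(1\le i\le k).$$
Ranks in different positions are never equal. Let $n$ be the least integer with $2^n\ge k(\ell(N)+1)$. Then $2^n\le Ck\log N$, and all ranks of integers $t\le N$ are less than $2^n$. Below, $m$ ranges over $[0,2^n)$, and
$$[m]_s=2^s\lfloor m/2^s\rfloor\qquad(0\le s\le n).$$

In the next lemma, $m$ is the largest rank and $p$ is its position. Each group of variables is replaced by one variable, except that the group containing $p$ needs two when it is not a singleton.

**Lemma 2.6.** *Fix $p\in\{1,\dots,k\}$ and split $\{1,\dots,k\}$ into intervals, called groups. Let $d$ be the number of groups if $\{p\}$ is a group, and this number plus one otherwise. Let*
$$n=\tau_0\ge\tau_1\ge\dots\ge\tau_p=0\le\dots\le\tau_k\le\tau_{k+1}=n$$
*be integers, with $\tau_i$ constant on each group. Put $E_p^m=\{t:\rho_p(t)=m\}$. For $i\ne p$, suppose we have an integer $s_i\in[\tau_i,n]$ and sets $E_i^m\subset\mathbb N$ such that:*

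(a) *$E_i^m$ depends only on $[m]_{\tau_i}$, and $\rho_i\le[m]_{\tau_i}$ on $E_i^m$;*

(b) *$E_i^m\cap E_i^{m'}=\emptyset$ unless $[m]_{s_i}=[m']_{s_i}$.*

*Then*
$$\Big\|\sum_m\varphi(t_1+\dots+t_k)\prod_i1_{E_i^m}(t_i)\Big\|_h\le(2k)^d\,2^{W/2}\|\varphi\|_{M_d},$$
*where*
$$W=\sum_{i<p}\big(\min(\tau_{i-1},s_i)-\tau_i\big)+\sum_{i>p}\big(\min(\tau_{i+1},s_i)-\tau_i\big).$$

**Proof.** Assume that $\varphi(u_1+\dots+u_d)=\xi_1(u_1)\cdots\xi_d(u_d)$ with contractive factors. Extend the $\xi_j$ by zero to the negative integers.

*Step 1: a factorization for fixed $m$.* Call a group a left group if it lies before $p$, or if it contains $p$ and is not $\{p\}$. Call it a right group if it lies after $p$. List the left groups in order as $G_1,\dots,G_{l-1}$, and the right groups as $G_{l+1},\dots,G_d$.

For $j\ne l$, let $\tau$ be the value of $\tau_i$ on $G_j$, and put
$$R_j=2^{\lfloor[m]_\tau/k\rfloor},\qquad U_j=\lceil R_j/(2k)\rceil.$$
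Attach to $G_j$ its own copy of $\ell_2(\mathbb Z)$, with basis $(e_w)$ and coordinate functionals $(e_w^*)$. Define
$$X_j(t)=U_j^{-1/2}\sum_{0\le u<U_j}\xi_j(u)\otimes e_{t-u}^*\qquad(j<l),$$
$$X_j(t)=U_j^{-1/2}\sum_{0\le u<U_j}\xi_j(u)\otimes e_{t-u}\qquad(j>l).$$
These rows and columns are contractions. Define also
$$Z(t)=\prod_{j\ne l}U_j^{-1/2}\ \sum_w\xi_l\Big(t+\sum_{j\ne l}w_j\Big)\otimes\Big(\bigotimes_{j<l}e_{w_j}\Big)\Big(\bigotimes_{j>l}e_{w_j}\Big)^*,$$
where the sum is over $-U_j<w_j<kR_j$. Each $w_j$ takes at most $(1+2k^2)U_j$ values. The norm of a block matrix is at most the $\ell_2$ sum of the norms of its entries, so $\|Z(t)\|\le(2k)^d$. In products, every operator acts as the identity on the copies of $\ell_2(\mathbb Z)$ which it does not involve.

Let $t_i\in E_i^m$ for all $i$, and put $t_{G_j}=\sum_{i\in G_j}t_i$. By (a), $t_i<R_j$ for $i\in G_j$. Hence $w_j=t_{G_j}-u_j$ lies in the range above whenever $0\le u_j<U_j$. Moreover $R_j\le2^{\ell(t_p)}$, so $\sum_{j\ne l}u_j<2^{\ell(t_p)-1}$. This gives $\sum_{j\ne l}u_j\le t_p$, also when $t_p=0$.

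Put $t_*=t_p$ if $\{p\}$ is a group, and $t_*=0$ otherwise. The product
$$X_1(t_{G_1})\cdots X_{l-1}(t_{G_{l-1}})\,Z(t_*)\,X_{l+1}(t_{G_{l+1}})\cdots X_d(t_{G_d})$$
is the average, over the $u_j$ with $j\ne l$, of
$$\xi_1(u_1)\cdots\xi_l\Big(\sum_it_i-\sum_{j\ne l}u_j\Big)\cdots\xi_d(u_d).$$
All the arguments are nonnegative, so this average equals $\varphi(t_1+\dots+t_k)$.

If $\Lambda e_w=e_{w+1}$, then $X_j(t+t')=X_j(t)\Lambda^{-t'}$ for $j<l$, and $X_j(t+t')=\Lambda^tX_j(t')$ for $j>l$. So $X_j(t_{G_j})$ is an ordered product of contractions, each depending on a single $t_i$. If $\{p\}$ is not a group, absorb $Z(0)$ into the last factor of the group containing $p$. Multiplying by the indicators, we obtain
$$\varphi(t_1+\dots+t_k)\prod_i1_{E_i^m}(t_i)=A_1^m(t_1)\cdots A_k^m(t_k).$$
The underlying Hilbert spaces do not depend on $m$. The function $A_i^m$ vanishes off $E_i^m$ and depends on $m$ only through $[m]_{\tau_i}$. It is contractive, except at one position where the bound is $(2k)^d$.

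*Step 2: summation over $m$.* Write $e_{\mu,\mu'}$ for matrix units. With $\mu$ running over the multiples of $2^{\tau_i}$ in $[0,2^n)$, put
$$\Xi_i(t)=\sum_\mu e_{[\mu]_{\tau_{i-1}},\,\mu}\otimes A_i^\mu(t)\quad(i<p),\qquad\Xi_i(t)=\sum_\mu e_{\mu,\,[\mu]_{\tau_{i+1}}}\otimes A_i^\mu(t)\quad(i>p),$$
$$\Xi_p(t)=\sum_me_{[m]_{\tau_{p-1}},\,[m]_{\tau_{p+1}}}\otimes A_p^m(t).$$
Since $[m]_n=0$, the product $\Xi_1(t_1)\cdots\Xi_k(t_k)$ is the scalar $\sum_mA_1^m(t_1)\cdots A_k^m(t_k)$.

The matrix $\Xi_p(t)$ has at most one nonzero entry. For $i<p$, each column of $\Xi_i(t)$ has at most one nonzero entry. In a given row, $[\mu]_{\tau_{i-1}}$ is prescribed, and by (b) the nonzero entries also have a common value of $[\mu]_{s_i}$. So a row has at most $2^{\min(\tau_{i-1},s_i)-\tau_i}$ nonzero entries. The norm of $\Xi_i(t)$ is at most the square root of this number times $\max_\mu\|A_i^\mu(t)\|$. The case $i>p$ is symmetric. Multiplying these bounds proves the lemma. ∎

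**Proof of Theorem 2.1.**

*Lower bound.* Let $k_0\in\{3,4\}$ have the parity of $k$, and take $\varphi$ from Lemma 2.4 for $k_0$ and $\lambda$. Since $\|\lambda^2\varphi\|_{M_j}\le C\lambda^j$ for all $j\ge1$, Lemma 1.3(iii) gives $\|\lambda^2\varphi\|_{B_c}<1$ for $c=(C+2)\lambda$. By Lemma 1.3(i),
$$\lambda^2\varphi(t)=\langle S^t\xi,\eta\rangle$$
on a Hilbert space $V$, with $\|\xi\|,\|\eta\|\le1$, $\|S^t\|\le c$ and $S^L=0$.

Define $Q(a,x,a')=a\xi+x$ on $\mathbb C\oplus V\oplus\mathbb C$, and $Jy=(0,y,\langle y,\eta\rangle)$ on $V$. Both have norm at most $\sqrt2$, and $QJ=I$. The operator $JSQ$ shows that $\lambda^2\varphi$ is of type $(\theta,L)$, where $\theta=2c\ge1+\lambda$.

Put $b=\lambda^2$, increase $L$ to $\max(L,4b,k)$, and apply Lemma 2.5 a total of $(k-k_0)/2$ times. We obtain a function $\psi$ of type $(\theta,L')$ with
$$\log L'\lesssim\lambda^{k-2},\qquad\|\psi\|_{M_k}\gtrsim\lambda^k,\qquad\|\psi\|_{M_d}\le\theta^d\lesssim\lambda^d.$$
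For large $N$, choose $\lambda\asymp(\log N)^{1/(k-2)}$ so that $L'\le N$. This proves the lower bound for all $d$ at once. For bounded $N$ there is nothing to prove.

*Upper bound.* The case $d=2$ is Lemma 1.2. Assume $d\ge3$, and put $h=k-2$ and $r=k-d$, so that $1\le r\le h-1$. Let $\varphi$ be supported in $[0,N]$, with $\|\varphi\|_{M_d}\le1$.

The intervals $I_s(m)=\big[[m]_{s+1},[m]_s\big)$, $0\le s<n$, some of which are empty, partition $[0,m)$. The interval $I_s(m)$ depends only on $[m]_s$. Conversely, any $\mu\in I_s(m)$ determines $[m]_s=[\mu]_s+2^s$. For $1\le p\le k$ and $s=(s_i)_{i\ne p}\in[0,n)^{k-1}$, put
$$\Phi_{p,s}=\sum_m\varphi(t_1+\dots+t_k)\,1_{\rho_p(t_p)=m}\prod_{i\ne p}1_{\rho_i(t_i)\in I_{s_i}(m)}.$$
Then $\varphi(t_1+\dots+t_k)=\sum_{p,s}\Phi_{p,s}$.

Fix $(p,s)$. Put $\sigma_p=0$ and
$$\sigma_i=\min(s_1,\dots,s_i)\quad(i<p),\qquad\sigma_i=\min(s_i,\dots,s_k)\quad(i>p).$$
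Give the edge $\{i,i+1\}$ the weight $|\sigma_i-\sigma_{i+1}|/2$. Call each edge not containing $p$ a *link*. If $1<p<k$, count the two edges containing $p$ together as one further link, whose weight is the sum of their weights. There are always $h$ links. Their weights $x_1,\dots,x_h$ satisfy
$$\sum x_j=\frac{s_1+s_k}2\le n\quad\text{if }1<p<k,\qquad\sum x_j\le\frac n2\quad\text{otherwise}.\tag{2.7}$$

Choose $r$ links of least weight, and write their total weight as $nr/h-\Delta(p,s)$. By (2.7), $\Delta(p,s)\ge0$. Take as groups the connected components of the graph on $\{1,\dots,k\}$ formed by the chosen edges. If the double link is not chosen, there are $d$ groups and $\{p\}$ is one of them. If it is chosen, there are $d-1$ groups and $\{p\}$ is not one of them.

Let $\tau_i$ be the minimum of $\sigma$ on the group of $i$. Then Lemma 2.6 applies to $\Phi_{p,s}$. If $i<p$ is the first index of its group, its term in $W$ is $\sigma_i-\tau_i$. The other indices $i<p$ contribute $0$. The same holds symmetrically after $p$. By telescoping, $W/2$ is the total weight of the chosen links. Hence
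$$\|\Phi_{p,s}\|_h\lesssim2^{nr/h}\,2^{-\Delta(p,s)}.\tag{2.8}$$

To sum (2.8) without loss, we show that for $D\ge1$ only $O(D^k)$ pairs $(p,s)$ have $\Delta(p,s)\le D$. There are $kn^{k-1}$ pairs in all, so we may assume $D<n/(2h^2)$.

For such a pair put $y_j=x_j-n/h$. Then $\sum y_j\le0$, and any $r$ of the $y_j$ have sum at least $-D$. Averaging over the sets of $r$ indices which omit $j$ gives $y_j\le(h-1)D/r$. Using a set of $r$ indices which contains $j$, we then get $y_j\ge-hD$. Thus
$$|x_j-n/h|\le hD<n/(2h)\qquad(1\le j\le h).$$
By (2.7), it follows that $1<p<k$ and $s_1,s_k\ge n-2h^2D$.

Every link has positive weight, so the running minimum drops at each step and $s_i=\sigma_i$ for all $i\ne p$. For $1<i<p$, the difference $s_{i-1}-s_i$ is therefore within $2hD$ of $2n/h$. The same holds for $s_{i+1}-s_i$ when $p<i<k$. This leaves $O(D^{k-1})$ choices, as required.

Consequently $\sum_{p,s}2^{-\Delta(p,s)}\lesssim\sum_{D\ge1}D^k2^{-D}\lesssim1$. By (2.8),
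$$\|\varphi\|_{M_k}\lesssim2^{nr/h}\lesssim(\log N)^{(k-d)/(k-2)}.\qquad∎$$

The case $d=2$, $k=3$ has an interpretation on $H^1$. The norm $\|\varphi\|_{M_2}$ is the completely bounded norm of $\varphi$ as a Fourier multiplier of $H^1$. Its shift-bounded norm is
$$\|\varphi\|_{sb}=\sup_{\|f\|_{H^1}\le1}\int\sup_{t\ge0}\Big|\sum_r\widehat f(r)\varphi(r+t)z^r\Big|,$$
and $\|\varphi\|_{sb}\le\|\varphi\|_{M_3}$ by [P1, Lemma 2.3].

**Theorem 2.7.** *The supremum of $\|\varphi\|_{sb}/\|\varphi\|_{M_2}$ over the functions supported in $[0,N]$ has order $\log N$.*

**Proof.** The upper bound follows from Lemma 1.2. For the lower bound, take the function $\varphi$ of Lemma 2.4 with $k=3$, and take $f=K$. At $t=uN_p$ the sum equals
$$n^{-1}\sum_r\kappa(r)^2(\omega^{pn+u}z)^r.$$
When $|\arg(\omega^{pn+u}z)|\le1/b$, its modulus is at least $n^{-1}\gamma b\cos1\ge\lambda/4$. These $b$ arcs are disjoint and have total measure $1/\pi$. Hence $\|\varphi\|_{sb}\ge\lambda/(4\pi)$, while $\|\varphi\|_{M_2}\le C$. We may take $\lambda\asymp\log N$. ∎

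## §3. The gaps involving the spaces $B_c$

By Corollary 2.2, $M_2$ is as far from $B_c$ as Lemma 1.2 allows. For $d\ge3$ and $c>1$ the gap is slightly smaller.

**Theorem 3.1.** *Let $d\ge3$ and $c>1$. There are $a_1,a_2>0$ such that, for large $N$,*
$$e^{-a_1\sqrt{\log\log N}}\log N\le\Gamma_N(M_d,B_c)\le e^{-a_2\sqrt{\log\log N}}\log N .$$

**Theorem 3.2.** *Let $1\le c<c'$, and put*
$$\gamma_-=\frac{\log(c'/c)}{(3+\sqrt{\log c'})^2},\qquad\gamma_+=\frac{\log(c'/c)}{\log c'}.$$
*Then*
$$(\log N)^{\gamma_-}\lesssim\sup_{\deg P\le N}\frac{|||P|||_{c'}}{|||P|||_c}\lesssim(\log N)^{\gamma_+}.$$

The proofs use versions of the two halves of Theorem 2.1 in which the dependence on $k$ is explicit.

**Lemma 3.3.** *For every $\theta\ge4$ and every odd $k$, there is a function $\psi$ of type $(\theta,L)$, with $\log L\le\theta^k$, such that*
$$\|\psi\|_{B_c}\ge\theta^{-1}\Big(\frac\theta{8c}\Big)^k\qquad(c\ge1).$$

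**Proof.** Put $b=\lfloor\theta^2/2\rfloor$. Then
$$1+\sqrt b\le\theta,\qquad b/16\ge(\theta/8)^2,\qquad\log(4b)\le\theta.$$
The nilpotent shift on $\mathbb C^3$ shows that $1_{\{2\}}$ is of type $(\theta,4b)$. Its $M_1$ norm is $1$. After $(k-1)/2$ applications of Lemma 2.5 we have $\log L\le\theta^k$ and $\|\psi\|_{M_k}\ge(\theta/8)^{k-1}$. Now use (1.1). ∎

**Lemma 3.4.** *For $k\ge3$ we have $\Gamma_N(M_3,M_k)\le Ck^6(\log N)^{1-1/(2k)}$.*

**Proof.** We use the notation of Lemma 2.6. Put $w=\lfloor n/k\rfloor$ and $a_i=n-iw$. Given $t_1,\dots,t_k\le N$, let $m=\rho_p(t_p)$ be the largest rank. Let $j\le p$ be the first index with $\rho_j(t_j)\ge[m]_{a_j}$. Splitting according to $(p,j)$ gives at most $k^2$ pieces.

Each piece has the form in Lemma 2.6, with the following sets for $i\ne p$:
$$E_i^m=\begin{cases}\{\rho_i<[m]_{a_i}\},&i<j,\\ \{[m]_{a_j}\le\rho_j<m\},&i=j,\\ \{\rho_i<m\},&i>j.\end{cases}$$
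The groups are $\{1,\dots,j-1\}$, omitted if empty, with $\tau_i=a_{j-1}$, and $\{j,\dots,k\}$, with $\tau_i=0$. Take $s_j=a_j$ if $j<p$, and $s_i=n$ in all other cases. Conditions (a) and (b) hold, the number $d$ is at most $3$, and
$$W\le(n-a_{j-1})+a_j+n=2n-w.$$
Thus $\Gamma_N(M_3,M_k)\le k^2(2k)^32^{n-w/2}$. Since $2^n\le Ck\log N$, the lemma follows. ∎

**Proof of Theorem 3.1.** Put $q=\log N$. Choose an odd integer $k$ with $|k-\sqrt{\log q}|\le1$, and put $\theta=q^{1/k}$. For large $N$, Lemma 3.3 and (1.1) give
$$\Gamma_N(M_d,B_c)\ge q\,(8c)^{-k}\theta^{-d-1},$$
which is the lower bound.

For the upper bound we may take $d=3$. By Lemmas 1.3(iii) and 3.4,
$$\Gamma_N(M_3,B_c)\le3+Cq\sum_{k\ge3}k^6c^{-k}q^{-1/(2k)}.$$
The arithmetic-geometric mean inequality gives
$$c^{-k/2}q^{-1/(2k)}\le\exp\big(-\sqrt{\log c\,\log q}\big),$$
and the series $\sum k^6c^{-k/2}$ converges. ∎

**Proof of Theorem 3.2.** By (1.3), it suffices to estimate $\Gamma_N(B_{c'},B_c)$ for large $N$. For $\varphi$ supported in $[0,N]$, Lemmas 1.3(ii) and 1.2 give
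$$\|\varphi\|_{B_c}\le\|\varphi\|_{B_1}^{\gamma_+}\|\varphi\|_{B_{c'}}^{1-\gamma_+}\le(Cc'^2\log N)^{\gamma_+}\|\varphi\|_{B_{c'}}.$$

For the lower bound, put
$$u=\sqrt{\log c'},\qquad y=\tfrac32(u+3),\qquad\theta=c'e^y.$$
Let $k$ be the largest odd integer with $\theta^k\le\log N$, and take $\psi$ from Lemma 3.3. Write $c'=c^{1-\alpha}\theta^\alpha$, so that $\alpha=\log(c'/c)/\log(\theta/c)$. Since $\|\psi\|_{B_\theta}\le1$, convexity gives $\|\psi\|_{B_{c'}}\le\|\psi\|_{B_c}^{1-\alpha}$. Hence
$$\frac{\|\psi\|_{B_c}}{\|\psi\|_{B_{c'}}}\ge\|\psi\|_{B_c}^\alpha\gtrsim(\log N)^{\gamma},\qquad\gamma=\frac{\log(c'/c)}{\log\theta}\Big(1-\frac{\log8}{\log(\theta/c)}\Big).$$
As $\log8<9/4$ and $\log(\theta/c)\ge y$, the last factor is at least $(u+\frac32)/(u+3)$. Also $\log\theta=u^2+y\le(u+\frac32)(u+3)$. Therefore $\gamma\ge\gamma_-$. ∎

**Final Remarks.** Theorems 2.1 and 2.7 and Corollary 2.2 are sharp up to constant factors. The results of this section are less precise. We have not found the best constants in Theorem 3.1. In Theorem 3.2 the ratio $\gamma_-/\gamma_+$ tends to $1$ as $c'\to\infty$, uniformly in $c$, but we do not know the exact exponent for fixed $1<c<c'$.
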